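\documentclass[11pt,reqno]{amsproc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{times}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}

\title[Non-uniqueness for Vlasov-Poisson]{Localized shells and non-uniqueness for the Vlasov-Poisson equations with density in every $L^q$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We construct pairs of distinct solutions of the 3D Vlasov-Poisson equations, repulsive or attractive, which have the same compactly supported datum and whose densities are bounded in $L^q$ for every finite $q$. In spherical symmetry we find the exact growth of the $L^q$ norms at which uniqueness is lost. The method resembles the localization and multiscale superposition of steady Euler flows in \cite{clv}.
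\end{abstract}
\maketitle

\section{Introduction}
The Vlasov-Poisson equations govern a large system of particles which interact by the inverse square law and do not collide. The unknown is a distribution function $f(t,x,v)\ge0$, with $x,v\in\R^3$, which obeys
\begin{equation}\label{vp}
\partial_tf+v\cdot\nabla_xf+E\cdot\nabla_vf=0
\end{equation}
in the force field generated by its own density,
\begin{equation}\label{field}
E(t,x)=\gamma\int_{\R^3}\frac{x-y}{|x-y|^3}\,\rho(t,y)\,dy,\qquad \rho=\int_{\R^3}f\,dv .
\end{equation}
The sign $\gamma=1$ describes charges, and $\gamma=-1$ describes stars. Smooth solutions are constant along the characteristics $\ddot x=E(t,x)$, and they conserve the energy
\begin{equation}\label{energy}
\frac12\iint|v|^2f\,dx\,dv+\frac{\gamma}{8\pi}\int|E|^2dx .
\end{equation}
Smooth compactly supported data have global smooth solutions (\cite{batt}, \cite{pf}, \cite{lp}). Global weak or renormalized solutions exist for much rougher data (\cite{ars}, \cite{hh}, \cite{dl}). In this paper a weak solution is a nonnegative integrable function, weakly continuous in time, which solves (\ref{vp}, \ref{field}) in the sense of distributions. All our fields $E$ are bounded. The basic uniqueness result is the following.

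\begin{thm}\label{loeper}(Loeper, \cite{loe}) Two weak solutions with the same compactly supported datum and with densities in $L^\infty([0,T]\times\R^3)$ coincide on $[0,T]$.
\end{thm}

Unbounded densities are measured by a nondecreasing function $\Theta:[1,\infty)\to[1,\infty)$, through the condition
\begin{equation}\label{class}
\sup_t\|\rho(t)\|_{L^q}\le C\,\Theta(q)\qquad\text{for all }1\le q<\infty .
\end{equation}
Miot \cite{miot} proved uniqueness for $\Theta(q)=q$ (see also \cite{hm}), and logarithmic factors were added in \cite{ciss}. In the opposite direction, Majda, Majda and Zheng \cite{mmz} found non-uniqueness in one dimension for electron sheets, which are singular measures. To our knowledge it has remained open whether $L^\infty$ can be replaced by some $L^q$, $q<\infty$, in Theorem \ref{loeper}, and even whether finite energy weak solutions of (\ref{vp}, \ref{field}) are unique. The analogous question for the 2D Euler equations was answered by Vishik \cite{vis} in the presence of a force, and recently without force by Choi \cite{choi}, Coiculescu \cite{coi}, and Hou, Qin, Song and Zhang \cite{hou1}, \cite{hou2}. There the $L^q$ norms of vorticity are conserved. No such conservation law is available for $\rho$.

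We show that both questions have a negative answer. Assume that
\begin{equation}\label{osgood}
\int_1^\infty\frac{dq}{\sqrt{\Theta(q)}}<\infty,
\end{equation}
as is the case for $\Theta(q)=q^2\log^3(e+q)$. For each sign of $\gamma$ we construct a compactly supported, spherically symmetric datum which has two global, energy conserving solutions obeying (\ref{class}). The construction occupies Sections \ref{sph} and \ref{con}. It leads to Theorem \ref{rep} in Section \ref{repsec} for $\gamma=1$, and to Theorem \ref{att} in Section \ref{attsec} for $\gamma=-1$. In Section \ref{uniqsec} we prove that spherically symmetric solutions obeying (\ref{class}) are unique when the integral in (\ref{osgood}) diverges (Theorem \ref{uniq}). Our solutions belong to $L^p(\R^6)$ for all $p<2$, which reaches into the range of the existence theory of \cite{hh}. They are not bounded, and we do not address uniqueness for bounded $f$ of finite energy. Without symmetry, a gap remains between the growth rates $q$ and $q^2$.

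The method has an analogue in ideal fluids. Gavrilov \cite{gav} noticed that a steady Euler flow whose pressure is constant along trajectories can be cut along the levels of the pressure, into shells which do not feel each other. Constantin, La and Vicol \cite{clv} made this \emph{localizability} the basis of a general method. They then added up infinitely many rescaled shells with disjoint supports to obtain rough solutions which are locally smooth. Our construction has two similar steps, with the enclosed mass in the role of the pressure and with moving shells. The new point is that one and the same sequence of shells can be grouped into noninteracting blocks in two different ways. When $\gamma=1$, the two solutions are the superpositions
\[
(f_1+f_2)+(f_3+f_4)+\cdots\qquad\text{and}\qquad f_1+(f_2+f_3)+(f_4+f_5)+\cdots,
\]
in which only the shells in the same bracket ever touch.

Three other ideas have antecedents. Representing a spherical cluster by shells goes back to H\'enon \cite{hen}. The square root law for grazing contacts is familiar from impact oscillators \cite{nord}. A signal which climbs from arbitrarily small scales in finite time, as in Section \ref{attsec}, drives the cascades of \cite{choi}, \cite{hou2}, and appears in particle mechanics in \cite{per}. The dichotomy given by (\ref{osgood}) is a kinetic counterpart of the one proved in \cite{hou2} for vortex arrays.

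\section{Spherically Symmetric Vlasov-Poisson Equations}\label{sph}
A spherically symmetric $f$ is a function of $t$ and of
\[
r=|x|,\qquad w=\frac{x\cdot v}{r},\qquad \ell=|x\times v|^2,
\]
and in these variables $dx\,dv=4\pi^2dr\,dw\,d\ell$. By Newton's theorem,
\begin{equation}\label{newton}
E=\gamma\,m(t,r)\frac{x}{r^3},\qquad m(t,r)=\int_{|y|<r}\rho(t,y)\,dy .
\end{equation}
Along a characteristic, which we also call a particle, $\ell$ is constant and
\begin{equation}\label{char}
\ddot r=\frac{\ell}{r^3}+\gamma\,\frac{m(t,r)}{r^2}.
\end{equation}
We say that $f$ is a solution \emph{around the mass} $M\ge0$ if it solves the equations with $m$ replaced by $M+m$. The equations are invariant when lengths are multiplied by $a$, times by $s$ and masses by $a^3s^{-2}$. Under this scaling $\rho$ is multiplied by $s^{-2}$ and $f$ by $sa^{-3}$.

\begin{lemma}\label{exist} A nonnegative, spherically symmetric $C_0^\infty$ datum supported in $\{\ell>0\}$ has a unique smooth solution around the mass $M$, defined for all $t\in\R$.
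\end{lemma}
\noindent{\bf Proof.} Let $\bar M$ be the total mass, including $M$, and let $\ell\ge\ell_0>0$ on the support. Since $\ddot r\ge\ell_0r^{-3}-\bar Mr^{-2}\ge-C$, the velocity $\dot r$ is bounded below on $[0,T]$. While $r\le\ell_0/(2\bar M)$ and $\dot r<0$, the quantity $\dot r^2+\ell/(2r^2)$ does not increase. Hence $r\ge r_T>0$ on $[0,T]$, and the forces and velocities are bounded there. We may therefore replace the point mass by a fixed smooth radial density supported in $\{r<r_T\}$. The classical local theory (\cite{batt}, \cite{rein}) gives a unique smooth solution which continues as long as the velocities are bounded, and it is not affected by a smooth external field. Negative times follow by reversibility. \qed

\medskip
We can now describe localization. Suppose that at each time a sphere which does not meet the support of $\rho$ encloses the same mass $M$, so that no particle crosses the level $\{m=M\}$. By (\ref{newton}), the functions
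\[
\mathbf 1_{\{m<M\}}f\qquad\text{and}\qquad\mathbf 1_{\{m>M\}}f
\]
are again solutions, the second one around the mass $M$. This is the counterpart of the cutoff $u\mapsto\phi(p)u$ of \cite{gav}, \cite{clv}. Conversely, suppose that smooth solutions have nested, disjoint spatial supports at all times, and that each is a solution around the total mass of those inside it. Then their sum is a solution.

\section{Construction}\label{con}
We fix $\Theta$ obeying (\ref{osgood}), a small number $\delta>0$, and
\[
h=\delta^3,\qquad\eps=\delta^4,\qquad X=h\eps^2=\delta^{11}.
\]
In the units of a given shell, $\eps$ will be its mass, $h$ the time between its encounters with its two neighbors, and $X$ the depth of an encounter. A second parameter $0<\eta\le\delta^{13}$ is chosen after $\delta$. The constants $C$, and those in $O(\cdot)$, are absolute until Proposition \ref{sol}. The constants $C_\delta$ depend only on $\delta$.

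The time scales are
\[
s_n=\frac1{n^2}\sum_{k=1}^n\frac{k}{\sqrt{\Theta(k)}} .
\]
Because $\Theta$ is nondecreasing and obeys (\ref{osgood}),
\begin{equation}\label{sn}
\sum_ns_n<\infty,\qquad s_n\ge\frac1{2\sqrt{\Theta(n)}},\qquad n^2s_n\text{ is nondecreasing},\qquad\frac{s_{n+1}}{s_n}\to1 .
\end{equation}
We take $n_0\geq 2$ such that $|s_{n+1}/s_n-1|\le X$ for $n\ge n_0-1$, and we set
\[
a_n=(1+h)^{-n},\qquad m_n=\eps\,a_n^3s_n^{-2},\qquad M_n=\sum_{k>n}m_k,\qquad\kappa_n=M_n+\frac{m_n}2 .
\]
There is one shell of mass $m_n$ for each $n\ge n_0$, with larger indices lying closer to the origin. In \emph{frame $n$} we measure lengths in units of $a_n$, masses in units of $a_n^3s_n^{-2}$, and time in units of $s_n$, starting from a moment $\tau_n$ defined below. In this frame
\begin{equation}\label{masses}
m_n=\eps,\qquad m_{n\pm1}=\eps(1+O(h)),\qquad\kappa_n=O(\eps/h)=O(\delta),\qquad\kappa_{n+1}=\kappa_n+O(\eps).
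\end{equation}

We start with a sequence of reference orbits, each nearly tangent to the next. Let
\[
g=-\tfrac12\quad\text{if }\gamma=1,\qquad\qquad g=\tfrac38\quad\text{if }\gamma=-1 .
\]
In frame $n$, let $R_n$ solve
\begin{equation}\label{ref}
\ddot R_n=G(R_n),\qquad G(r)=\frac{\ell_n}{r^3}+\frac{\gamma\kappa_n}{r^2},\qquad R_n(0)=1+gX,\qquad\dot R_n(0)=1 .
\end{equation}
We choose $\ell_n$ so that $R_n$ reaches the radius $K=1+h$ with velocity $Ks_n/s_{n-1}$. In frame $n-1$ these are radius $1$ and velocity $1$. Because $\dot R_n^2+\ell_nR_n^{-2}+2\gamma\kappa_nR_n^{-1}$ is conserved, this requirement determines $\ell_n$, and gives
\begin{equation}\label{elln}
\ell_n=K^2-\frac{2K}{K+1}\gamma\kappa_n+O(X/h)=1+O(\delta).
\end{equation}
The velocity is $1+O(h)$ on the way, so the trip takes a time $T_n=h(1+O(h))$. In the original units we define
\[
\tau_n=\sum_{k>n}T_ks_k .
\]
Then $\tau_n\downarrow0$ and $\tau_{n-1}=\tau_n+T_ns_n$. Consequently, in frame $n$,
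\begin{equation}\label{tangent}
R_{n+1}(0)=1,\qquad\dot R_{n+1}(0)=1,\qquad\ell_n-\ell_{n+1}=4h+O(\delta h).
\end{equation}
To see the last relation, note that by (\ref{masses}, \ref{elln}) the values of $\ell_n$ and $\ell_{n+1}$, each in its own frame, differ by $O(\delta h)$. Passing from frame $n+1$ to frame $n$ multiplies $\ell_{n+1}$ by $K^{-4}(s_n/s_{n+1})^2=1-4h+O(h^2)$.

The \emph{window} $W_n$ is the time interval $|t|\le2\eps$ of frame $n$, and $t_0=-2\eps$ is its beginning. The windows are disjoint, they lie at positive original times, and $W_{n+1}$ precedes $W_n$.

Next we thicken the orbits. Let $\xi$ be uniformly distributed in $[-\frac12,\frac12]$, and let $\Xi$ be independent of $\xi$, with a smooth density compactly supported in the unit ball of $\R^3$. At time $t_0$ of frame $n$, the shell $f_n$ is the distribution of mass $\eps$ under which $(r,w,\ell)$ has the law of
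\begin{equation}\label{shell}
\left(R_n(t_0)+\vartheta_nX+\delta^9\eps\,\xi,\ \ \dot R_n(t_0)+\delta^9\xi,\ \ \ell_n-\gamma\eps\,\xi\right)+\eta\,\Xi .
\end{equation}
This is a $C_0^\infty$ function. Its particles are labelled by $\alpha=(\xi,\Xi)$. The shift $\vartheta_n$ is zero, except in Section \ref{attsec}, where one shell has $\vartheta_n=\frac32$. The dependence of $\ell$ on $\xi$ is chosen so that the centrifugal force cancels the force which the shell exerts on itself.

A \emph{schedule} is a subset $S$ of $\{n\ge n_0\}$ with infinite complement. It prescribes which neighbors interact, by the following rules.
\begin{itemize}
\item During a window $W_n$ with $n\in S$, the sum $f_n+f_{n+1}$ is a solution around the mass $M_{n+1}$, and both shells are transported by its characteristics.
\item At all times not covered by the first rule, $f_n$ is by itself a solution around the mass $M_n$.
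\end{itemize}
Each shell is linked to finitely many others, so Lemma \ref{exist} and (\ref{shell}) define all the $f_n$ for all real times. Before $W_n$ the shell $f_n$ evolves alone. Therefore
\begin{equation}\label{indep}
\text{at the original time }0,\ f_n\text{ does not depend on }S .
\end{equation}
We will find schedules whose rules agree with the true dynamics. For any schedule, a particle of shell $n$ obeys, in frame $n$,
\begin{equation}\label{crude}
\ddot r=\frac{\ell}{r^3}+\gamma\frac{\mu(t)}{r^2},\qquad\mu(t)=\kappa_n+O(\eps),\qquad t\in\R .
\end{equation}
We compare it with the free motion $Q(t)=\sqrt{1+2t+2t^2}$, and note that $Q^2\ge(1+t^2)/3$.

\begin{lemma}\label{one} If $r$ obeys (\ref{crude}) and $(r,\dot r,\ell)=(1,1,1)+O(\delta)$ at $t_0$, then $r=Q(1+O(\delta))$ and $|v|\le2$ for all $t\in\R$.
\end{lemma}
\noindent{\bf Proof.} We have $|v|^2=\dot r^2+\ell/r^2$, $\left|\frac d{dt}|v|\right|\le|\mu|/r^2$ and $\frac{d^2}{dt^2}r^2=2|v|^2+2\gamma\mu/r$. On an interval containing $t_0$ on which $r\ge Q/2$, these give $|v|^2=2+O(\delta)$ and then $r^2=Q^2+O(\delta(1+t^2))$. For small $\delta$ the interval extends to all of $\R$. \qed

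\medskip
The lemma applies to every particle of every shell, in its own frame. To compare neighbors we use the following terminology. The shell $n+1$ \emph{arrives with offsets in} a set $B\subset\R$ if, at time $t_0$ of frame $n$, each of its particles satisfies
\begin{equation}\label{arrive}
r-R_{n+1}=bX\ \text{ with }b\in B,\qquad|\dot r-\dot R_{n+1}|\le4\eps^2 .
\end{equation}
The \emph{overlap} of such a particle with shell $n$ is the number
\begin{equation}\label{overlap}
u=b-g-\vartheta_n .
\end{equation}

\begin{lemma}\label{two} Assume that shell $n+1$ arrives with overlaps in $[-3,2]$. Let $r_1$ be a particle of shell $n$, let $r_2$ be a particle of shell $n+1$ with overlap $u$, and let $z=r_1-r_2$. Then, in frame $n$,
\begin{equation}\label{z}
z(t)=\frac{2ht^2}{Q}-uX+O\left(\delta X+\frac{\delta ht^2}{Q}\right)\qquad\text{for all }t\in\R,
\end{equation}
and $\ddot z\ge3h$ in $W_n$. In particular, $z\ge-3X$ at all times, $z\ge ht^2/Q$ outside $W_n$, and $z>0$ at all times if $u\le-\frac14$.
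\end{lemma}
\noindent{\bf Proof.} By (\ref{masses}), both particles obey (\ref{crude}) in frame $n$, and Lemma \ref{one} applies to both. By (\ref{tangent}, \ref{shell}), their values of $\ell$ differ by $4h+O(\delta h)$. Subtracting the two equations and using $\eps=\delta h$, we obtain
\begin{equation}\label{zeq}
\ddot z+kz=\frac{4h}{Q^3}+O\left(\frac{\delta h}{Q^2}\right),\qquad k(t)=\frac3{Q^4}+O\left(\frac\delta{Q^3}\right).
\end{equation}
The difference $R_n-R_{n+1}$ obeys an equation of the same form, and at $t=0$ it has value $gX$ and derivative $0$. Its second derivative in $W_n$ is thus $4h(1+O(\delta))$. Together with (\ref{shell}, \ref{arrive}) and $\eps^2=\delta h\eps$, this gives
\[
z(t_0)=8X-uX+O(\delta X),\qquad\dot z(t_0)=-8h\eps+O(\delta h\eps).
\]
The function $Z=2ht^2/Q$ solves $\ddot Z+3Q^{-4}Z=4hQ^{-3}$. Indeed, $t^2/(2Q)$ is the derivative at $\ell=1$ of the free motion $\sqrt{(1+t)^2+\ell t^2}$ with respect to $\ell$. Hence $\zeta=z-Z+uX$ satisfies
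\[
\ddot\zeta+k\zeta=O(\delta hQ^{-2}),\qquad\zeta(t_0)=O(\delta X),\qquad\dot\zeta(t_0)=O(\delta h\eps).
\]
We integrate twice and apply Gronwall's inequality to $|\zeta|/(1+|t-t_0|)$, using $\int(1+|t|)|k|\,dt\le C$. The result is
\[
|\zeta|\le C\delta\left(X+h\eps|t-t_0|+\frac{h(t-t_0)^2}{1+|t-t_0|}\right)\le C\delta\left(X+\frac{ht^2}Q\right),
\]
which is (\ref{z}). The bound on $\ddot z$ follows from (\ref{zeq}), because $z=O(X)$ in $W_n$. Finally, $t^2/Q$ increases with $|t|$ on each half line, so $ht^2/Q\ge3X$ outside $W_n$. The remaining assertions follow. \qed

\medskip
By (\ref{z}), an overlap $u>0$ lasts for a time close to $\eps\sqrt{2u}$. The next lemma converts this time into an offset at the following window.

\begin{lemma}\label{transfer} If $\delta$ is small, and $\eta$ is small in terms of $\delta$, then the following hold for all $n\geq n_0$ and all schedules.

(i) If $n\notin S$, then shell $n$ arrives with offsets $\vartheta_n+O(\delta)$.

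(ii) If $n\in S$, $\vartheta_n=0$, and shell $n+1$ arrives with overlaps in $[u_-,u_+]\subset[\frac14,2]$, then shell $n$ arrives with offsets $b$ such that
\[
\sqrt{2u_-}-C\delta\le-\gamma b\le\sqrt{2u_+}+C\delta .
\]
\end{lemma}
\noindent{\bf Proof.} We work in frame $n$, on the interval $[t_0,t_1]$, where $t_1=h(1+O(\delta))$ is the beginning of $W_{n-1}$. On this interval all particles of shell $n$ have $r_\alpha=1+O(h)$.

Let $\frac12+F_\alpha(t)$ be the fraction of the mass of shell $n$ which lies inside $r_\alpha(t)$. In case (ii), and for $t\in W_n$, let $e_\alpha(t)$ be the mass of shell $n+1$ which lies outside $r_\alpha(t)$. Otherwise let $e_\alpha=0$. The mass felt by the particle $\alpha$ is $\kappa_n+\eps F_\alpha-e_\alpha$. In view of (\ref{shell}),
\begin{equation}\label{fine}
\ddot r_\alpha=G(r_\alpha)+\gamma\eps\,\xi_\alpha\left(\frac1{r_\alpha^2}-\frac1{r_\alpha^3}\right)+\gamma\,\frac{\eps(F_\alpha-\xi_\alpha)-e_\alpha}{r_\alpha^2}+O(\eta).
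\end{equation}

We first show that the particles remain essentially ordered by $\xi$. Set
\[
\omega(t)=\sup_\alpha|F_\alpha(t)-\xi_\alpha|,\qquad\Omega(t)=\eta+\int_{t_0}^t\omega .
\]
For two particles of shell $n$, let $y=r_\alpha-r_\beta$, with $\Delta=\xi_\alpha-\xi_\beta\ge0$. Since $r^{-2}-r^{-3}=O(h)$, equation (\ref{fine}) gives
\begin{equation}\label{y}
|\ddot y|\le C\left(|y|+\eps h\Delta+|e_\alpha-e_\beta|+\omega+\eta\right).
\end{equation}

In case (ii), let $z$ be the difference between $r_\alpha$ and a particle of shell $n+1$. By Lemma \ref{two}, $\ddot z\ge3h$ in $W_n$, and $z$ has an interior minimum which is at most $-X/5$. Therefore $\dot z^2\ge6hX/10$, and so $|\dot z|\ge\frac34h\eps$, wherever $|z|\le X/10$. By convexity,
\[
\left|\{t\in W_n:\ |z(t)|\le\lambda\}\right|\le\frac{C\lambda}{h\eps}
\]
for $\lambda\le X/10$. For larger $\lambda$ this is trivial, because $W_n$ has length $4\eps$. Now $|e_\alpha-e_\beta|$ is at most the mass of the particles of shell $n+1$ for which $|z|\le|y|$, and that shell has mass $O(\eps)$. Thus, in both cases,
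\begin{equation}\label{ediff}
\int_{t_0}^t|e_\alpha-e_\beta|\le\frac Ch\,\sup_{[t_0,t]\cap W_n}|y| .
\end{equation}

Let $V(t)=\sup_{[t_0,t]}|\dot y|$. Initially $y=\delta^9\eps\Delta+O(\eta)$ and $\dot y=\delta^9\Delta+O(\eta)$. We integrate (\ref{y}), using (\ref{ediff}), $\eps/h=\delta$ and $\eps h^2=\delta^{10}$, and find
\[
\int_{t_0}^t|\ddot y|\le C\delta\left(V+\delta^9\Delta\right)+C_\delta\Omega .
\]
For small $\delta$ this implies $V\le2\delta^9\Delta+C_\delta\Omega$, and then $\dot y\ge\frac12\delta^9\Delta-C_\delta\Omega$. Hence
\[
y(t)\ge\delta^9\eps\Delta-C_\delta\Omega(t).
\]
So two particles are ordered as their labels $\xi$ are, as soon as these labels differ by more than $C_\delta\Omega(t)$. Since $\xi$ is uniformly distributed, $\omega\le C_\delta\Omega$. Gronwall's inequality gives $\omega\le C_\delta\eta$, and we fix $\eta$ so that $\omega\le h$.

We can now compare (\ref{fine}) with (\ref{ref}). The deviation $d=r_\alpha-R_n$ satisfies
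\[
\ddot d=-\gamma(1+O(h))\,e_\alpha+O(|d|)+O(\eps h),\qquad d(t_0)=\vartheta_nX+O(\delta^{13}),\qquad\dot d(t_0)=O(\delta^9).
\]
The function $e_\alpha\ge0$ is supported in $W_n$, and $I=\int e_\alpha\,dt=O(\eps^2)$. It follows that $d=O(X)$, and that
\begin{equation}\label{d}
d(t_1)=\vartheta_nX-\gamma hI+O(\delta X),\qquad\dot d(t_1)=-\gamma I+O(\delta\eps^2).
\end{equation}
In case (i), $I=0$. In case (ii), (\ref{z}) shows that a particle of shell $n+1$ with overlap $u$ lies outside $r_\alpha$ for a time $\eps(\sqrt{2u}+O(\delta))$. Integrating over shell $n+1$, we get
\[
\sqrt{2u_-}-C\delta\le\eps^{-2}I\le\sqrt{2u_+}+C\delta .
\]
Since $h\eps^2=X$, and the change to frame $n-1$ introduces only factors $1+O(h)$, the lemma follows from (\ref{d}). \qed

\medskip
We call a schedule \emph{consistent} if, for every $n\ge n_0$, shell $n+1$ arrives with overlaps in $[-3,2]$, and with overlaps in $[-3,-\frac14]$ when $n\notin S$.

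\begin{prop}\label{sol} If $S$ is consistent, then $f=\sum_{n\ge n_0}f_n$ is a global weak solution of (\ref{vp}, \ref{field}), smooth for $x\ne0$. Its support is bounded on bounded time intervals, it is bounded in $L^p(\R^6)$ for every $p<2$, and it obeys (\ref{class}). These bounds do not depend on $S$ or on the shifts.
\end{prop}
\noindent{\bf Proof.} By Lemma \ref{two}, shell $n+1$ lies strictly inside shell $n$, except possibly during $W_n$ when $n\in S$. During that window it protrudes by at most $3X$, in frame $n$. At the same time, again by Lemma \ref{two}, the gaps between shells $n+2$ and $n+1$, and between shells $n$ and $n-1$, are at least $h^3/8$, which is much larger than $X$. So no other two shells meet. The mass enclosed by each particle is therefore exactly the one prescribed by the schedule, and each $f_n$ solves (\ref{vp}) with the field (\ref{newton}) of the sum. Shells are separated at the ends of the windows, so each $f_n$ is smooth in time as well.

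From now on, constants may depend on $\delta$, $\eta$ and $\Theta$. In the original units, Lemma \ref{one} and the transport of $f_n$ give
\begin{equation}\label{bounds}
f_n\le C\frac{s_n}{a_n^3},\qquad\text{and}\qquad|v|\le\frac{2a_n}{s_n},\quad\frac{a_n}2\le|x|\le C\frac{a_n}{s_n}(1+t)\quad\text{on the support of }f_n .
\end{equation}
By (\ref{sn}), $s_n\ge cn^{-2}$, so $a_n/s_n\to0$. This bounds the support, and shows that the sum is locally finite away from $x=0$. Moreover,
\[
\|f_n\|_{L^p}^p\le m_n\|f_n\|_{L^\infty}^{p-1}\le Ca_n^{6-3p}s_n^{p-3},
\]
which decays exponentially when $p<2$.

The density $\rho_n$ of $f_n$ is at most $Cs_n^{-2}$, by (\ref{bounds}). Treating the cases $n\le\lfloor q\rfloor$ and $n>\lfloor q\rfloor$ separately, we deduce from (\ref{sn}) that $s_n^{-2}\le C\Theta(q)(1+n/q)^4$. Also, $(1+n/q)^{4q}\le C^q(1+h)^n$. At most two shells meet at any point, and hence
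\[
\|\rho\|_{L^q}^q\le C^q\sum_na_n^3s_n^{-2q}\le\left(C\Theta(q)\right)^q\sum_na_n^2 .
\]
This is (\ref{class}). In particular $E$ is bounded, and the equations for the $f_n$ can be summed. \qed

\begin{rem}\label{cons}
The solution is Lagrangian. Indeed, a radial field with locally bounded density is locally Lipschitz, and the shells stay away from the origin, so $f$ is transported by a measure preserving flow of characteristics. It also conserves the energy (\ref{energy}). The velocities are bounded, so the current $j=\int vf\,dv$ is bounded in $L^2$, and the kinetic energy has derivative $\int j\cdot E\,dx$. On the other hand, (\ref{newton}) gives $\partial_tE=-4\pi\gamma j$.
\end{rem}

\section{The Repulsive Case}\label{repsec}
Let $\gamma=1$, so that $g=-\frac12$, and let all the shifts vanish. We take for $S$ either the even or the odd integers $n\ge n_0$.

If $n\notin S$, then by Lemma \ref{transfer}(i) shell $n$ arrives with offsets $O(\delta)$. By (\ref{overlap}), its overlaps with the next shell are $\frac12+O(\delta)$. An undisturbed shell thus grazes its outer neighbor.

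If $n\in S$, then $n+1\notin S$, and Lemma \ref{transfer}(ii) applies with $u_\pm=\frac12+O(\delta)$. Shell $n$ arrives with offsets $-1+O(\delta)$, and so with overlaps $-\frac12+O(\delta)$. A shell which has been grazed thus misses its outer neighbor.

Both schedules are therefore consistent. Proposition \ref{sol} gives two solutions, and by (\ref{indep}) they have the same datum. Each is a superposition of smooth blocks $f_n+f_{n+1}$, $n\in S$, with disjoint supports, together with the single shell $f_{n_0}$ if $n_0\notin S$.

To see that the solutions differ, consider the sphere $r=R_n-X/2$ at time $t_0$ of frame $n-1$. At that time all the shells are strictly nested. The sphere encloses a mass at least $M_n+m_n$ if $n\in S$, and at most $M_n$ if $n\notin S$. These times tend to $0$ as $n\to\infty$. We have obtained the following result.

\begin{thm}\label{rep} Let $\gamma=1$ and let $\Theta$ obey (\ref{osgood}). There exists a nonnegative, compactly supported, spherically symmetric datum $f^0$, smooth for $x\ne0$ and belonging to $L^p(\R^6)$ for all $p<2$, for which (\ref{vp}, \ref{field}) have two global weak solutions whose densities differ on every interval $(0,T)$. Both solutions are spherically symmetric, Lagrangian and smooth for $x\ne0$. They have bounded support on bounded time intervals, conserve the energy, and obey (\ref{class}). In particular, $\rho\in L^\infty(0,\infty;L^q(\R^3))$ for every $q<\infty$.
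\end{thm}

\begin{rem}
Since $\nabla\times E=0$ and $\partial_tE=-4\pi j$, the two solutions also solve the nonrelativistic Vlasov-Maxwell system, with zero magnetic field.
\end{rem}

\section{The Attractive Case}\label{attsec}
Let $\gamma=-1$, so that $g=\frac38$. We first take $S=\emptyset$ and no shifts. By Lemma \ref{transfer}(i), all offsets are $O(\delta)$ and all overlaps are $-\frac38+O(\delta)$. The schedule is consistent, and it gives a solution $\bar f$ in which no two shells ever touch. Let $f^0$ be its datum.

An encounter now pushes the outer shell outward, so that one encounter causes the next. For $N>n_0$ we take
\[
S=\{n_0,\dots,N-1\},\qquad\vartheta_N=\tfrac32,\qquad\vartheta_n=0\quad\text{for }n\ne N .
\]
For $n>N$, shell $n$ arrives with offsets $O(\delta)$. Its overlaps are $-\frac38+O(\delta)$, or $-\frac{15}8+O(\delta)$ when $n=N+1$. We claim that for $n\le N$ shell $n$ arrives with offsets in
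\[
B=\left[\tfrac{11}8,\tfrac{13}8\right].
\]
For $n=N$ this is Lemma \ref{transfer}(i). If it holds for shell $n+1$, the overlaps of that shell lie in $[1,\frac54]$. By Lemma \ref{transfer}(ii), the offsets of shell $n$ then lie within $C\delta$ of $[\sqrt2,\sqrt{5/2}]$, an interval contained in the interior of $B$. This proves the claim, and shows that the schedule is consistent. It gives a solution $f^N=\sum_nf^N_n$ whose datum differs from $f^0$ only in shell $N$, and so by at most $2m_N$ in $L^1$.

We let $N\to\infty$. The bounds (\ref{bounds}) and (\ref{class}) are uniform in $N$, so the fields $E^N$ are uniformly bounded and uniformly H\"older continuous in $x$. By (\ref{vp}), the $f_n^N$ are equicontinuous in time as distributions. Along a subsequence, $f_n^N(t)$ converges weakly to some $f_n(t)$ for every $n$ and $t$. The masses $m_n$ are summable, so $\rho^N(t)$ converges weakly to the density of $f=\sum_nf_n$, and $E^N(t)$ converges locally uniformly to its field $E(t)$. Thus each $f_n$ solves (\ref{vp}) with the field $E$, and $f$ is a weak solution with datum $f^0$. It inherits (\ref{bounds}) and (\ref{class}), and Remark \ref{cons} applies to it.

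Finally, consider the sphere $r=R_n+X$ at time $t_0$ of frame $n-1$. For $\bar f$ it encloses a mass at least $M_n+m_n$. For $f^N$ with $N\ge n$ it encloses a mass at most $M_n$, and the same is then true for $f$. This proves our second result.

\begin{thm}\label{att} Let $\gamma=-1$ and let $\Theta$ obey (\ref{osgood}). There exists a nonnegative, compactly supported, spherically symmetric datum $f^0$, smooth for $x\ne0$ and belonging to $L^p(\R^6)$ for all $p<2$, for which (\ref{vp}, \ref{field}) have two global weak solutions whose densities differ on every interval $(0,T)$. Both solutions are spherically symmetric and Lagrangian. They have bounded support on bounded time intervals, conserve the energy, and obey (\ref{class}).
\end{thm}

\section{Uniqueness in Spherical Symmetry}\label{uniqsec}
Condition (\ref{osgood}) cannot be weakened in Theorems \ref{rep} and \ref{att}. We compare characteristics, as in \cite{loe} and \cite{miot}. The gain comes from the fact that for radial densities the $L^q$ bound on $\nabla E$ does not lose a factor $q$.

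\begin{thm}\label{uniq} Let $\gamma=\pm1$ and assume that the integral in (\ref{osgood}) diverges. Two spherically symmetric weak solutions on $[0,T]$ which have bounded support, obey (\ref{class}), and have the same datum, coincide.
\end{thm}
\noindent{\bf Proof.} Let $\rho_i$ and $E_i$, $i=1,2$, be the densities and the fields. The fields are bounded, so by the superposition principle (\cite[Theorem 8.2.1]{ags}) each solution is the time marginal of a measure on characteristics $Y_i(t)$. We couple the two measures, conditionally on the initial position and velocity, into a measure $\pi$. Let $U$ be defined by
\[
\ddot U=\int|E_1(t,Y_1)-E_2(t,Y_2)|\,d\pi,\qquad U(0)=\dot U(0)=0 .
\]
Then $U$ is nondecreasing, $\ddot U\le C$, and $\int|Y_1-Y_2|\,d\pi\le U$. It suffices to prove that $U=0$.

Let $\mathcal M$ be the Hardy-Littlewood maximal operator. By (\ref{newton}), $|\nabla E_1|\le C\mathcal M\rho_1$. We set $H=\mathcal M\mathcal M\rho_1+\rho_1+\rho_2$. The maximal theorem gives $\|H\|_{L^q}\le C_0\Theta(q)$ for all $q\ge2$, with $C_0\ge1$ independent of $q$. The pointwise Sobolev inequality (\cite{haj}) gives, for $x,y$ outside a null set,
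\[
|E_1(x)-E_1(y)|\le C|x-y|\,(H(x)+H(y)).
\]
Also, by (\ref{newton}), if $m^{(i)}$ are the enclosed masses, then
\[
\|E_1-E_2\|_{L^1}=4\pi\int_0^\infty|m^{(1)}-m^{(2)}|\,dr\le4\pi\int|Y_1-Y_2|\,d\pi\le4\pi U .
\]
We split $E_1(Y_1)-E_2(Y_2)$ into $E_1(Y_1)-E_1(Y_2)$ and $(E_1-E_2)(Y_2)$, and we separate the regions where $H\le\lambda$ and $H>\lambda$, with $\lambda=eC_0\Theta(q)$. Because $Y_i$ and $E_i$ are bounded, and $Y_i(t)$ has density $\rho_i\le H$,
\[
\ddot U\le C\lambda U+C\int_{\{H>\lambda\}}H^2dx\le C\lambda U+C\lambda^2e^{-q}.
\]
Let $k\ge1$ be an integer, and take $q=2k$. While $U\le e^{-k}$ we obtain $\ddot U\le C(A+A^2)$, where $A=\Theta(2k)e^{-k}$. Since also $\ddot U\le C$, it follows that $\ddot U\le CA$. Multiplying by $\dot U$ and integrating from $t=0$ gives
\[
\dot U\le C\sqrt{\Theta(2k)}\,e^{-k}\qquad\text{while }U\le e^{-k}.
\]
So $U$ needs a time at least $c\,\Theta(2k)^{-1/2}$ to grow from $e^{-k-1}$ to $e^{-k}$. These times have a divergent sum, and therefore $U$ vanishes on $[0,T]$. \qed

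\begin{thebibliography}{99}
\bibitem{ags} L. Ambrosio, N. Gigli, G. Savar\'e, \emph{Gradient Flows in Metric Spaces and in the Space of Probability Measures}, 2nd ed., Birkh\"auser, 2008.
\bibitem{ars} A. A. Arsen'ev, Global existence of a weak solution of Vlasov's system of equations, USSR Comput. Math. Math. Phys. 15 (1975).
\bibitem{batt} J. Batt, Global symmetric solutions of the initial value problem of stellar dynamics, J. Differential Equations 25 (1977).
\bibitem{choi} H. Choi, Nonuniqueness of solutions to 2D incompressible Euler equations with unbounded vorticity, arXiv:2610.37653.
\bibitem{coi} M. P. Coiculescu, Non-uniqueness of weak solutions to the unforced two-dimensional Euler equations with vorticity in $L^1\cap L^p$, Parts I and II, arXiv:2610.30655, arXiv:2611.10211.
\bibitem{clv} P. Constantin, J. La, V. Vicol, Remarks on a paper by Gavrilov: Grad-Shafranov equations, steady solutions of the three dimensional incompressible Euler equations with compactly supported velocities, and applications, Geom. Funct. Anal. 29 (2019).
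\bibitem{ciss} G. Crippa, M. Inversi, C. Saffirio, G. Stefani, Existence and stability of weak solutions of the Vlasov-Poisson system in localised Yudovich spaces, Nonlinearity 37 (2024).
\bibitem{dl} R. J. DiPerna, P.-L. Lions, Solutions globales d'\'equations du type Vlasov-Poisson, C. R. Acad. Sci. Paris S\'er. I 307 (1988).
\bibitem{gav} A. V. Gavrilov, A steady Euler flow with compact support, Geom. Funct. Anal. 29 (2019).
\bibitem{haj} P. Haj\l asz, Sobolev spaces on an arbitrary metric space, Potential Anal. 5 (1996).
\bibitem{hen} M. H\'enon, L'\'evolution initiale d'un amas sph\'erique, Ann. Astrophys. 27 (1964).
\bibitem{hm} T. Holding, E. Miot, Uniqueness and stability for the Vlasov-Poisson system with spatial density in Orlicz spaces, Contemp. Math. 710 (2018).
\bibitem{hh} E. Horst, R. Hunze, Weak solutions of the initial value problem for the unmodified non-linear Vlasov equation, Math. Methods Appl. Sci. 6 (1984).
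\bibitem{hou1} T. Y. Hou, X. Qin, P. Song, W. Zhang, Nonuniqueness of the 2D Euler evolutions with $L^1\cap L^p$ vorticity, arXiv:2610.40553.
\bibitem{hou2} T. Y. Hou, X. Qin, P. Song, W. Zhang, A sharp uniqueness-nonuniqueness dichotomy for neutral vortex arrays in 2D Euler equations, arXiv:2610.40552.
\bibitem{lp} P.-L. Lions, B. Perthame, Propagation of moments and regularity for the 3-dimensional Vlasov-Poisson system, Invent. Math. 105 (1991).
\bibitem{loe} G. Loeper, Uniqueness of the solution to the Vlasov-Poisson system with bounded density, J. Math. Pures Appl. 86 (2006).
\bibitem{mmz} A. J. Majda, G. Majda, Y. Zheng, Concentrations in the one-dimensional Vlasov-Poisson equations I: Temporal development and non-unique weak solutions in the single component case, Phys. D 74 (1994).
\bibitem{miot} E. Miot, A uniqueness criterion for unbounded solutions to the Vlasov-Poisson system, Comm. Math. Phys. 346 (2016).
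\bibitem{nord} A. B. Nordmark, Non-periodic motion caused by grazing incidence in an impact oscillator, J. Sound Vib. 145 (1991).
\bibitem{per} J. P\'erez Laraudogoitia, A beautiful supertask, Mind 105 (1996).
\bibitem{pf} K. Pfaffelmoser, Global classical solutions of the Vlasov-Poisson system in three dimensions for general initial data, J. Differential Equations 95 (1992).
\bibitem{rein} G. Rein, Collisionless kinetic equations from astrophysics: the Vlasov-Poisson system, in \emph{Handbook of Differential Equations: Evolutionary Equations}, Vol. III, Elsevier, 2007.
\bibitem{vis} M. Vishik, Instability and non-uniqueness in the Cauchy problem for the Euler equations of an ideal incompressible fluid, Parts I and II, arXiv:1805.09426, arXiv:1805.09440.
\end{thebibliography}
\end{document}
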